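\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[authoryear]{natbib}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{uremark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\bma}{\bm{\alpha}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\e}{\varepsilon}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\tr}{tr}

\title{A Zero--One Law for Discrepancies of Linear Forms with Frequencies on a Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

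\begin{document}
\maketitle

\begin{abstract}
We study the discrepancy of the $N^d$ points $k_1\alpha_1+\dots+k_d\alpha_d \bmod 1$, $1\le k_j\le N$, when the frequency vector is confined to a submanifold of $\R^d$. Let $\varphi$ be positive and nondecreasing. On a connected analytic manifold of dimension at least two that lies in no hyperplane, we prove that the discrepancy is almost surely $O((\log N)^d\varphi(\log\log N))$ if and only if $\sum 1/\varphi(n)<\infty$. For $\R^d$ itself, this replaces the factor $\varphi^3$ in a theorem of Wu by the optimal factor $\varphi$. The lower bound holds on every $C^1$ manifold. The upper bound holds on every nondegenerate manifold, curves included, with one more factor $\log\log N$. The main step is a variance estimate for the number of rational points near a manifold.
\end{abstract}

\section{Introduction}

Let $\T=\R/\Z$, and let $\varphi$ be a positive nondecreasing function on $(0,\infty)$. \citet{Khintchine} showed that the discrepancy of $\alpha,2\alpha,\dots,N\alpha$ in $\T$ is $O(\log N\cdot\varphi(\log\log N))$ for almost every $\alpha$ exactly when $\sum 1/\varphi(n)$ converges. For the Kronecker sequence $n\bma$ in $\T^d$, \citet{Schmidt} obtained the almost sure bound $(\log N)^{d+1+\e}$. \citet{Beck} then proved Khintchine's criterion in every dimension, with $(\log N)^d$ in place of $\log N$.

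The dual problem concerns the values of one linear form in $d\ge2$ variables. For $\bma\in\R^d$ and an arc $I\subset\T$, put
\[
D(\bma,I;N_1,\dots,N_d)=\#\{\bk\in\Z^d:\ 1\le k_j\le N_j,\ \bk\cdot\bma\bmod 1\in I\}-|I|\,N_1\cdots N_d .
\]
We consider the maximal discrepancy over cubes, and its larger variant over boxes:
\[
\Delta(\bma;N)=\sup_{0<x\le1}|D(\bma,[0,x);N,\dots,N)|,\qquad
\Delta^*(\bma;N)=\sup_{I,\ N_j\le N}|D(\bma,I;N_1,\dots,N_d)|.
\]
\citet{Wu} proved that for Lebesgue almost every $\bma\in\R^d$,
\begin{equation}\label{wu}
\sum_{n=1}^\infty\frac1{\varphi(n)}<\infty\ \Longrightarrow\ \Delta(\bma;N)\ll_{\bma,\varphi}(\log N)^d\varphi^3(\log\log N),
\end{equation}
and that $\Delta(\bma;N)\gg(\log N)^d\varphi(\log\log N)$ infinitely often when the series diverges.

In this paper we close the gap between these two bounds, and we allow the frequencies $\alpha_1,\dots,\alpha_d$ to depend on one another. On a submanifold, ``almost every'' refers to its volume measure.

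\begin{theorem}\label{main}
Let $\M\subset\R^d$ be a connected real-analytic submanifold of dimension at least two which is not contained in an affine hyperplane. Let $\varphi$ be positive and nondecreasing. Then, for almost every $\bma\in\M$,
\begin{align}
\sum_{n=1}^\infty\frac1{\varphi(n)}<\infty\ &\Longrightarrow\ \lim_{N\to\infty}\frac{\Delta^*(\bma;N)}{(\log N)^d\varphi(\log\log N)}=0,\label{conv}\\
\sum_{n=1}^\infty\frac1{\varphi(n)}=\infty\ &\Longrightarrow\ \limsup_{N\to\infty}\frac{\Delta(\bma;N)}{(\log N)^d\varphi(\log\log N)}=\infty.\label{div}
\end{align}
\end{theorem}

The theorem applies, for example, to $\R^d$, to the unit sphere when $d\ge3$, and to the surface $(x,y,xy)$. Our second theorem covers curves and manifolds of finite smoothness. A manifold is \emph{nondegenerate} if, near almost every point, it has a $C^l$ chart, for some $l\ge2$, whose partial derivatives of orders $1,\dots,l$ at that point span $\R^d$.

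\begin{theorem}\label{second}
Let $d\ge2$, let $\M\subset\R^d$ be a $C^1$ submanifold of positive dimension, and let $\varphi$ be positive and nondecreasing.
\begin{itemize}
\item[(a)] The implication \eqref{div} holds for almost every $\bma\in\M$.
\item[(b)] If $\M$ is nondegenerate and $\sum1/\varphi(n)<\infty$, then for almost every $\bma\in\M$,
\[
\Delta^*(\bma;N)=o\big((\log N)^d\,\log\log N\cdot\varphi(\log\log N)\big).
\]
\end{itemize}
\end{theorem}

\begin{uremark}
Convergence of the series forces $n=o(\varphi(n))$. So \eqref{wu} holds on every nondegenerate manifold, with $\varphi^2$ in place of $\varphi^3$. Some hypothesis is needed for an upper bound, since $\Delta(\bma;N)\gg N$ whenever $\alpha_1=\alpha_2$.

We expect \eqref{conv} to hold on all nondegenerate manifolds. We do not prove this for curves or for non-analytic manifolds, where a factor $\log\log N$ separates (a) from (b). The only step that requires analyticity and a second dimension is Proposition~\ref{variance}.
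\end{uremark}

\textbf{Motivation.}

A constraint such as $\alpha_1^2+\dots+\alpha_d^2=1$, or $\alpha_j=x^j$, places $\bma$ in a null set, about which \eqref{wu} says nothing. Such constraints are the subject of Diophantine approximation on manifolds; see \citet{KM}.

The discrepancy is governed by the divisors $q\|q\alpha_1\|\cdots\|q\alpha_d\|$, whose almost sure size in $\R^d$ was found by \citet{Gallagher}. The convergence half of his theorem was recently extended to nondegenerate manifolds by \citet{BDY} and \citet{CSTY}. It controls the smallest divisor, whereas we must control a sum of reciprocals of divisors. Divergence results were obtained by \citet{ChowYang} for lines in the plane and by \citet{ChowYu} for hypersurfaces in high dimension; for planar curves see also the preprint arXiv:2612.20652. The divergence statement that we need is proved in full below.

\medskip
\textbf{Plan of the paper.}

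In Section~\ref{sec:det} we bound the discrepancy from above and below in terms of the divisors, for every $\bma$.

Section~\ref{sec:first} gives a first moment estimate for the small divisors on a manifold. This is enough for Theorem~\ref{second}(b), but it loses a factor $\log\log N$. Section~\ref{sec:var} proves the variance estimate that recovers this factor. Section~\ref{sec:conv} combines the two estimates and proves the upper bounds.

In Section~\ref{sec:div} we prove Theorem~\ref{second}(a), which contains \eqref{div}. The proofs of two lemmas are given in the appendices.

\section{Two deterministic bounds}\label{sec:det}

\subsection{Notations}

We write $e(t)=e^{2\pi it}$ and $\wh F(a)=\int F(w)e(-a\cdot w)\,dw$. The distance to the nearest integer is $\|\cdot\|$; for vectors and matrices we take the maximum over the entries. The symbol $|\cdot|$ denotes the maximum norm or Lebesgue measure, and $|s|_1=s_1+\dots+s_d$ for $s\in\Z_{\ge0}^d$. Put
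\[
P_{\bma}(q)=q\prod_{j=1}^d\|q\alpha_j\|,\qquad h(y)=\min\{y^{-1},y^{-3/2}\},\qquad h(0)=\infty .
\]

\subsection{The upper bound}

Dyadic smoothing near the faces of a box is familiar from lattice point problems; see \citet{Skriganov}. Here it removes the need for any cancellation between Fourier modes.

\begin{proposition}\label{upper}
For every $\bma\in\R^d$ and $N\ge2$,
\[
\Delta^*(\bma;N)\ll_d(\log N)^d+\sum_{1\le q\le N^d}h(P_{\bma}(q)).
\]
\end{proposition}

\begin{proof}
We may assume that the right side is finite. For $s\ge0$, let $\tau_s$ be the continuous piecewise linear function on $[0,\infty)$ with nodes $0,1,2,4,8,\dots$ which equals $1$ at $2^s$ and $0$ at all other nodes. For $N_j\le N$ set
\[
w_{j,s}(t)=\tau_s\big(\max\{0,\min\{t,N_j+1-t\}\}\big).
\]
On $\Z$, the sum $\sum_s w_{j,s}$ is the indicator of $\{1,\dots,N_j\}$, and $w_{j,s}=0$ unless $2^s\le N$. The function $w_{j,s}$ has support of length $O(2^s)$, slopes $O(2^{-s})$ and $O(1)$ corners. Summing by parts twice gives
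\begin{equation}\label{hat}
\sum_{k\in\Z}w_{j,s}(k)e(k\theta)\ll\min\{2^s,\,2^{-s}\|\theta\|^{-2}\}.
\end{equation}

The counting measure of our points is the sum of $O((\log N)^d)$ positive measures
\[
\nu_s=\sum_{\bk\in\Z^d}\prod_{j=1}^d w_{j,s_j}(k_j)\,\delta_{\bk\cdot\bma},\qquad s\in\Z_{\ge0}^d,\quad 2^{s_j}\le N .
\]
The Erd\H{o}s--Tur\'an inequality \citep{DT} states that
\[
|\nu(I)-|I|\nu(\T)|\ll\frac{\nu(\T)}H+\sum_{q=1}^H\frac{|\wh\nu(q)|}q
\]
for a positive measure $\nu$ on $\T$. We apply it to $\nu_s$ with $H=2^{|s|_1}\le N^d$. The first term is $O(1)$. With $u_j=2^{s_j}\|q\alpha_j\|$, estimate \eqref{hat} gives
\[
\frac{|\wh\nu_s(q)|}q\ll\frac1{P_{\bma}(q)}\prod_{j=1}^d\min\{u_j,u_j^{-1}\}.
\]
Now fix $q$ and sum over those $s$ with $q\le2^{|s|_1}$, that is, with $u_1\cdots u_d\ge P_{\bma}(q)$. The sum of the last product is $O(1)$. It is also at most
\[
P_{\bma}(q)^{-1/2}\sum_s\prod_j\min\{u_j^{3/2},u_j^{-1/2}\}\ll P_{\bma}(q)^{-1/2}.
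\]
Hence $q$ contributes $O(h(P_{\bma}(q)))$.
\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{lower}
For every $\bma\in\R^d$ and all positive integers $q,X$,
\[
\max_{N\le X}\Delta(\bma;N)\gg_d\min\{X/q,\ 1/P_{\bma}(q)\}.
\]
\end{proposition}

\begin{proof}
Let $c=1/(16d)$. By Dirichlet's theorem, there is a multiple $q'\le c^{-d}q$ of $q$ with $\theta_j:=\|q'\alpha_j\|\le c$ for all $j$. Note that $\theta_j\ll\|q\alpha_j\|$.

If $X\theta_j\le1/2$, exclude the integers $N<cX$. Otherwise exclude those $N\le X$ with $\|N\theta_j\|<c$; there are at most $(X\theta_j+2)(2c/\theta_j+1)\le15cX$ of them. Since $15cd<1$, some $N\in[1,X]$ is excluded for no $j$. Summing geometric series, we get
\[
\Big|\sum_{1\le k_j\le N}e(q'\bk\cdot\bma)\Big|\gg\prod_{j=1}^d\min\{X,\theta_j^{-1}\}\gg\min\{X,\ q/P_{\bma}(q)\}.
\]
Integration by parts bounds the left side by $2\pi q'\Delta(\bma;N)$.
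\end{proof}

\section{The first moment on a manifold}\label{sec:first}

Let $f=(f_1,\dots,f_d)$ be a $C^l$ chart defined on an open subset of $\R^m$, where $l\ge2$. Suppose that its derivatives of orders $1,\dots,l$ at $x_0$ span $\R^d$. Let $B$ be a sufficiently small cube centred at $x_0$. In Sections~\ref{sec:first}--\ref{sec:conv}, constants may depend on $f$ and $B$.

\begin{proposition}\label{first}
There is $c>0$ with the following property. If $Q\ge2$, $T_1,\dots,T_d\ge1$ and $T_1\cdots T_d\le Q^{5/4}$, then there is a set $\cS\subset B$ with $|\cS|\ll Q^{-c}$ such that
\[
\int_{B\setminus\cS}\#\{Q\le q<2Q:\ \|qf_j(x)\|\le1/T_j\text{ for all }j\}\,dx\ll\frac Q{T_1\cdots T_d}.
\]
\end{proposition}

The removal of $\cS$ is the method of \citet{BY}, in the Fourier-analytic form of \citet{SST}. Weighted counts of this kind underlie the work of \citet{BDY} and \citet{CSTY}. We give the short proof.

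We use \citet[Theorem 1.4]{BKM}, which provides $c'>0$ with the following property. Let $0<\delta\le1$, $K>0$ and $T_j\ge1$, and suppose that $\eta:=\delta KT_1\cdots T_d/\max_jT_j\le1$. Then the set of $x\in B$ for which
\begin{equation}\label{bkm}
\|b\cdot f(x)\|<\delta,\qquad|\nabla(b\cdot f)(x)|<K,\qquad|b_j|<T_j\quad(1\le j\le d)
\end{equation}
has a solution $b\in\Z^d\setminus\{0\}$ has measure $\ll\max\{\delta,\eta\}^{c'}$.

\begin{proof}[Proof of Proposition~\ref{first}]
Put $\ell=(Q\max_jT_j)^{-1/2}$. Let $\cS$ be the set defined by \eqref{bkm} with $\delta=1/Q$ and $K=1/(Q\ell)$. Then $\eta\le Q^{-1/4}$, so $|\cS|\ll Q^{-c}$.

Cover $B$ by $O(\ell^{-m})$ cubes $J$ of side $\ell$. Suppose that $J$ contains a point $z\in B\setminus\cS$. For $x\in J\cap B$ and $y=q(x-z)$, we have $|y|\le2Q\ell$ and
\[
qf_j(x)=qf_j(z)+\nabla f_j(z)\cdot y+O(1/T_j).
\]
Choose a Schwartz function $W\ge0$ which is at least $1$ on a sufficiently large interval around $0$ and has $\wh W$ supported in $(-1,1)$. The integral of our count over $J\cap B$ is at most
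\[
Q^{-m}\sum_{q\in\Z}W\Big(\frac qQ\Big)\int_{\R^m}\prod_{i=1}^mW\Big(\frac{y_i}{Q\ell}\Big)\prod_{j=1}^d\sum_{p\in\Z}W\big(T_j(qf_j(z)+\nabla f_j(z)\cdot y-p)\big)\,dy .
\]
By Poisson summation, this equals
\[
\frac{Q\ell^m}{T_1\cdots T_d}\sum_{b_0\in\Z,\ b\in\Z^d}\wh W\big(Q(b_0-b\cdot f(z))\big)\prod_{i=1}^m\wh W\big(-Q\ell\,b\cdot\partial_if(z)\big)\prod_{j=1}^d\wh W\Big(\frac{b_j}{T_j}\Big).
\]
Since $z\notin\cS$, only the term $b_0=0$, $b=0$ survives. Summing over $J$ finishes the proof.
\end{proof}

\section{The variance on a manifold of dimension at least two}\label{sec:var}

In this section $f$ is an analytic chart on a connected open subset of $\R^m$, where $m\ge2$, and $1,f_1,\dots,f_d$ are linearly independent. Put $n=d+1\ge3$. Given $T_1,\dots,T_d\ge1$, set $Q=T_1\cdots T_d$ and consider the unimodular lattice
\[
\Lambda_x=\big\{\big(q/Q,\ T_1(p_1-qf_1(x)),\dots,T_d(p_d-qf_d(x))\big):\ q,p_1,\dots,p_d\in\Z\big\}.
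\]
Coordinates in $\R^n$ are numbered from $0$ to $d$. The main result of the section is the following.

\begin{proposition}\label{variance}
For almost every $x_0$ there are a neighbourhood $B$ of $x_0$ and a constant $C_0$ with the following property. Let $\rho\ge2$ and $\min_jT_j\ge\rho^{C_0}$. Let $F$ be a smooth real function supported in $\{w\in\R^n: w_0\ge1/\rho,\ |w|\le\rho\}$, with $|\partial^\nu F|\ll_\nu\rho^{1+|\nu|_1}$ for all multi-indices $\nu$. Then there is a set $\cS$ with $|\cS|\ll1/\rho$ such that
\[
\int_{B\setminus\cS}\Big|\sum_{w\in\Lambda_x}F(w)-\int_{\R^n}F\Big|^2dx\ll\|F\|_2^2+1 .
\]
\end{proposition}

This is the order of the variance for a Haar-random lattice \citep{Rogers}. After Poisson summation, each dual vector contributes a wave supported near a strip in a two-dimensional piece of the manifold. Transversal strips give orthogonal waves, as in the classical second moment argument for linear forms in several variables \citep{Sprindzuk}. We show that parallel strips rarely overlap. A different way of transferring second moments to hypersurfaces is developed by \citet{ChowYu}.

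\subsection{The dual lattice}

There are finitely many orderings of the $T_j$, and a change of coordinates affects only the constants. So we may assume $T_1\ge\dots\ge T_d$ and choose the coordinates freely.

Let $j$ be the least index with $df_1\wedge df_j\not\equiv0$. It exists because $f$ is an immersion and $m\ge2$. We take $x_0$ outside the zero set of this form, which is a null set, and use coordinates with $x_1=f_1$ and $x_2=f_j$. Then $f_1,\dots,f_{j-1}$ depend only on $x_1$. Let $B$ be a small cube in these coordinates.

The dual lattice $\Lambda_x^*$ consists of the vectors
\[
a_b(x)=\Big(Q\Big(b_0+\sum_{i=1}^db_if_i(x)\Big),\ \frac{b_1}{T_1},\dots,\frac{b_d}{T_d}\Big),\qquad b\in\Z^n .
\]
For $a\in\R^n$ write $a'=(a_1,\dots,a_d)$; the vector $a_b'$ does not depend on $x$. Define
\[
\pi_x(a)=\big(\pi_{x,1}(a),\pi_{x,2}(a)\big)=\Big(\sum_{i=1}^d\frac{T_i}{T_1}\,a_i\,\partial_1f_i(x),\ \sum_{i=j}^d\frac{T_i}{T_j}\,a_i\,\partial_2f_i(x)\Big).
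\]
This depends only on $a'$, and $|\pi_x(a)|\ll|a'|$. The next lemma is proved in Appendix~\ref{app:trans}.

\begin{lemma}\label{trans}
If $B$ is small enough, there is $C_1\ge1$ with the following property. Let $\theta=\rho^{-C_1}$ and $T_d\ge\theta^{-d}$. Let $\cS$ be the set of $x\in2B$ for which at least one of the following holds:
\begin{itemize}
\item[(i)] some nonzero $a\in\Lambda_x^*$ has $|a|\le\rho^5$ and $|\pi_{x,1}(a)|\le\theta$;
\item[(ii)] some linearly independent $a,\tilde a\in\Lambda_x^*$ have $|a|,|\tilde a|\le\rho^5$ and $|\det(\pi_x(a),\pi_x(\tilde a))|\le\theta$.
\end{itemize}
Then $|\cS|\ll1/\rho$.
\end{lemma}

We prove Proposition~\ref{variance} with this set $\cS$. We may assume that $\rho$ is large. The constant $C_0$ is chosen last. We call a quantity \emph{negligible} if it is $O(\rho^{-A})$, where $A$ can be made as large as we wish by enlarging $C_0$.

By Poisson summation, the function to be estimated is
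\[
\mathcal E(x)=\sum_{b\ne0}\wh F(a_b(x)).
\]
Our assumptions give $|\wh F(a)|\ll_A\rho^{n+1}(1+|a|/\rho)^{-A}$ for every $A$, and $|\nabla\wh F|\ll\rho^{n+2}$.

Put $R=\rho^5/\theta$. For $y\in[-R,R]^2$ let
\[
x[y]=x+\Big(\frac{y_1}{QT_1},\frac{y_2}{QT_j},0,\dots,0\Big).
\]
Fix a smooth $\chi\ge0$ supported in $[-1,1]^2$ with integral $1$, and let $\langle\cdot\rangle$ denote integration against $R^{-2}\chi(y/R)\,dy$. Then
\begin{equation}\label{avg}
\int_{B\setminus\cS}|\mathcal E|^2\le\int_{\frac32B}\big\langle\mathbf 1_{x[y]\notin\cS}\,|\mathcal E(x[y])|^2\big\rangle\,dx .
\end{equation}

Fix $x\in\frac32B$ such that $x[y]\notin\cS$ for at least one $y\in[-R,R]^2$. Write $\pi_b=\pi_x(a_b)$ and
\[
\bar a_b(y)=a_b(x)+(\pi_b\cdot y,0,\dots,0).
\]
Taylor's formula, together with the fact that $f_1,\dots,f_{j-1}$ depend only on $x_1$, gives
\begin{equation}\label{lin}
|a_b(x[y])-\bar a_b(y)|+|\pi_{x[y]}(a_b)-\pi_b|\ll|a_b'|R^2/Q .
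\end{equation}
The factor $R^2/Q$ is negligible.

At a point outside $\cS$, condition (i) fails, so all nonzero dual vectors have norm $\gg\theta$. It follows that $|\bar a_b(y)|\asymp|a_b(x[y])|\gg\theta/R$ for all $b\neq0$ and all $y\in[-R,R]^2$. These lattices therefore have $O((HR/\theta)^n)$ points of norm at most $H$, for $H\ge1$. In particular, the vectors of norm larger than $\rho^2$ make a negligible total contribution to $\mathcal E(x[y])$.

\subsection{Removing the parallel strips}

Define the \emph{strip} of $b$ by
\[
\sigma_b=\{y\in[-R,R]^2:\ |\bar a_b(y)|\le2\rho^2\}.
\]
Let $\cA$ be the set of $b\ne0$ whose strip is nonempty. These satisfy $|a_b'|\le2\rho^2$ and $|a_b(x)|\ll\rho^2R$. Hence $\#\cA$ is bounded by a power of $\rho$ that does not depend on $C_0$.

We discard $b\in\cA$ in either of two cases.
\begin{itemize}
\item[(1)] The primitive vector $b^*$ of which $b$ is a positive multiple has $|\pi_{x,1}(a_{b^*})|\le\theta/2$.
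\item[(2)] There are $\tilde b\in\cA$, not proportional to $b$, and a real number $c$ such that
\[
\sigma_b\cap\sigma_{\tilde b}\ne\emptyset,\qquad|c|\le\rho^2,\qquad|\pi_{\tilde b}-c\pi_b|\le\rho^2/R .
\]
\end{itemize}

We claim that if $b$ is discarded, then $x[y]\in\cS$ for \emph{every} $y\in\sigma_b$. In case (1) this follows from \eqref{lin} and (i). In case (2), take $y^*\in\sigma_b\cap\sigma_{\tilde b}$. For $y\in\sigma_b$ we have $|\pi_b\cdot(y-y^*)|\le4\rho^2$. Hence $|\pi_{\tilde b}\cdot(y-y^*)|\ll\rho^4$, and so $|\bar a_{\tilde b}(y)|\ll\rho^4$. Moreover $|\det(\pi_b,\pi_{\tilde b})|\ll\rho^4/R=\theta/\rho$. By \eqref{lin}, condition (ii) holds at $x[y]$. This proves the claim.

Let $\cA'$ be the set of remaining vectors, and put
\[
Z(y)=\sum_{b\in\cA'}\wh F(\bar a_b(y)).
\]
If $x[y]\notin\cS$, then by the claim every nonzero $b\notin\cA'$ has $y\notin\sigma_b$, and so $|a_b(x[y])|>\rho^2$. Thus $\mathcal E(x[y])-Z(y)$ is negligible. The integrand in \eqref{avg} is therefore $\ll\langle|Z|^2\rangle+1$.

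\subsection{The off-diagonal terms}

Let $b,\tilde b\in\cA'$ be non-proportional. If their strips are disjoint, the product $\wh F(\bar a_b(y))\overline{\wh F(\bar a_{\tilde b}(y))}$ is negligible for every $y$. If the strips meet, the definition of $\wh F$ gives
\[
\Big|\big\langle\wh F(\bar a_b(y))\overline{\wh F(\bar a_{\tilde b}(y))}\big\rangle\Big|\le\iint|F(w)F(\tilde w)|\,\big|\wh\chi\big(R(w_0\pi_b-\tilde w_0\pi_{\tilde b})\big)\big|\,dw\,d\tilde w .
\]
Here $w_0,\tilde w_0\in[1/\rho,\rho]$. Since $b$ was not discarded, the inequality in (2) fails for $c=w_0/\tilde w_0$. So the argument of $\wh\chi$ has norm at least $\rho$, and this term is negligible too.

It remains to treat proportional pairs. Group $\cA'$ into multiples $ib^*$ of primitive vectors. As $|a_{b^*}'|\gg\theta$, we have $|i|\le R$. Apply Cauchy--Schwarz with weights $|i|^{-3/2}$ in each group, and then use \eqref{lin}. We obtain
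\[
\langle|Z|^2\rangle\ll\langle\Phi(x[y])\rangle+1,\qquad
\Phi(z):=\sum_{1\le i\le R}i^{3/2}\sum_{\substack{b\in\Z^n:\ |a_b'|\le2\rho^2\\|\pi_{z,1}(a_b)|\ge\theta/4}}|\wh F(ia_b(z))|^2 .
\]
By \eqref{avg}, it suffices to show that $\int_{2B}\Phi\ll\|F\|_2^2$.

\subsection{The diagonal terms}

Fix $i\le R$ and $b_1,\dots,b_d$ with $|a_b'|\le2\rho^2$, and let $\psi=b_1f_1+\dots+b_df_d$. Then
\[
\partial_1\psi(z)=T_1\pi_{z,1}(a_b),\qquad|\partial_1^2\psi|\ll T_1\rho^2 .
\]
Cut each segment of $2B$ in the $x_1$-direction into intervals of length $\asymp\theta\rho^{-3}$. Suppose that such an interval contains a point with $|\pi_{z,1}(a_b)|\ge\theta/4$. Then $\partial_1\psi$ is constant on it up to a factor $2$, and $\psi$ sweeps out a length $\gg T_1\theta^2\rho^{-3}\ge1$.

The sum over $b_0$ of $|\wh F(ia_b(z))|^2$ is a nonnegative $1$-periodic function of $\psi(z)$. Its mean on such an interval is therefore at most a constant times its mean over a period, which is
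\[
\frac1{iQ}\int_\R\big|\wh F(\tau,ib_1/T_1,\dots,ib_d/T_d)\big|^2\,d\tau .
\]
Now sum over all $b_1,\dots,b_d\in\Z$. Since $T_d/i>2\rho$, the support of $F$ fits into one period cell in the last $d$ variables. By Parseval's identity, the sum equals
\[
\frac1{iQ}\cdot\frac{Q}{i^d}\|F\|_2^2=i^{-n}\|F\|_2^2 .
\]
Thus $\int_{2B}\Phi\ll\sum_{i\ge1}i^{3/2-n}\|F\|_2^2\ll\|F\|_2^2$, because $n\ge3$. This proves Proposition~\ref{variance}.\qed

\section{Convergent part of the main theorems}\label{sec:conv}

For $k\ge1$ write $L=2^k$ and
\[
\Sigma_k(x)=\sum_{2^{L/2}\le q<2^L}h(P_{f(x)}(q)).
\]

\begin{proposition}\label{tail}
Let $k$ be large and $1\le\phi\le k^2$.
\begin{itemize}
\item[(a)] If Proposition~\ref{first} holds on $B$, then $|\{x\in B:\Sigma_k(x)>L^dk\phi\}|\ll1/\phi$.
\item[(b)] If Proposition~\ref{variance} also holds on $B$, then $|\{x\in B:\Sigma_k(x)>CL^d(k+\phi)\}|\ll1/\phi$ for a suitable constant $C$.
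\end{itemize}
\end{proposition}

\begin{proof}
A \emph{cell} is a pair $(s,v)\in\Z_{\ge0}^d\times\Z$ with $L/2\le|s|_1+v<L$. Put
\[
\cN_{s,v}(x)=\#\{2^{|s|_1+v}\le q<2^{|s|_1+v+1}:\ \|qf_j(x)\|\le2^{-s_j}\text{ for all }j\}.
\]
We say that $q$ \emph{belongs} to the cell if, in addition, $\|qf_j(x)\|>2^{-s_j-1}$ for all $j$. In that case $P_{f(x)}(q)\asymp2^v$. Let $\cN^\circ_{s,v}\le\cN_{s,v}$ be the number of such $q$.

Set $v_0=-\lceil\log_2(L^d\phi)\rceil$, so that $|v_0|\ll k$. The cells with $v\ge v_0$ have $|s|_1<2L$ and $v<L$, and Proposition~\ref{first} applies to each of them. Remove from $B$ the corresponding exceptional sets, whose total measure is $\ll L^{d+1}2^{-cL/2}\ll k^{-2}$. On what remains,
\begin{equation}\label{cellmean}
\int\cN_{s,v}\ll2^v\qquad(v\ge v_0).
\end{equation}

Remove also the points where some $\cN_{s,v_0}$ is nonzero. By \eqref{cellmean}, their measure is $\ll L^d2^{v_0}\le1/\phi$. If some $q\in[2^{L/2},2^L)$ belonged to a cell with $v\le v_0$, or had $P_{f(x)}(q)=0$, then by decreasing the $s_j$ we would find it counted by some $\cN_{s,v_0}$. Hence, on the remaining set,
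\begin{equation}\label{cells}
\Sigma_k\ll\sum_{v>v_0}\sum_sh(2^v)\,\cN^\circ_{s,v},\qquad\int h(2^v)\,\cN^\circ_{s,v}\ll\min\{1,2^{-v/2}\}.
\end{equation}
The integral of $\Sigma_k$ over this set is thus $O(kL^d)$, and Markov's inequality gives (a).

To prove (b), let $s$ satisfy $|s|_1<2L$ and $\min_js_j\ge L/k$. Define its \emph{level} $i\ge1$ by
\[
2^{-i}L\le\min_js_j<2^{1-i}L .
\]
Then $2^i\le2k$, and there are $O(2^{-i}L^d)$ vectors of level $i$. Call a cell $(s,v)$ \emph{central} if $s$ has a level $i$ and $v_0+di<v\le0$.

The other cells in \eqref{cells} have $v>0$, or $\min_js_j<L/k$, or $v_0<v\le v_0+di$. Their total integral is
\[
\ll L^d+k\cdot\frac{L^d}k+\sum_{i\ge1}i\,2^{-i}L^d\ll L^d .
\]
So they contribute at most $L^d\phi$ outside a set of measure $O(1/\phi)$.

For the central cells, fix a small $\delta>0$. Split the vectors of level $i$ into $O(2^{i(d-1)})$ blocks of diameter at most $\delta2^{-i}L$. In each block choose an element $t$, and form $\Lambda_x$ with $T_j=2^{t_j}$. Fix a smooth $W\ge0$ supported in $[1/4,4]$ and equal to $1$ on $[1/2,2]$. Put
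\[
F(w)=\sum_{(s,v)}2^{-v}\,W\big(2^{|t|_1-|s|_1-v}w_0\big)\prod_{j=1}^dW\big(2^{s_j-t_j}|w_j|\big),
\]
where the sum runs over the central cells with $s$ in the block. Their contribution to \eqref{cells} is at most $\sum_{w\in\Lambda_x}F(w)$.

Each summand of $F$ has integral $O(1)$, so the sum of $\int F$ over all blocks is $O(kL^d)$. The supports of the summands have volume $O(2^v)$ and overlap boundedly. Therefore
\[
\|F\|_2^2\ll(2^{-i}L)^d\sum_{v>v_0+di}2^{-v}\ll2^{-2di}L^{2d}\phi .
\]

Take $\rho=2^{(d+1)\delta2^{-i}L}$. Since $2^{-i}L\ge L/(2k)$ and $|v|\ll k$, the function $F$ satisfies the hypotheses of Proposition~\ref{variance} for large $k$. Also $\min_jT_j\ge\rho^{C_0}$ if $\delta$ is small enough. The exceptional sets of all the blocks have total measure $\ll k^{d-1}2^{-\delta L/k}\ll k^{-2}$. On their complement, the triangle inequality gives
\[
\Big\|\sum_{\text{blocks}}\Big(\sum_{w\in\Lambda_x}F(w)-\int F\Big)\Big\|_{L^2}\ll\sum_{i\ge1}2^{i(d-1)}\,2^{-di}L^d\phi^{1/2}\ll L^d\phi^{1/2}.
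\]
By Chebyshev's inequality, the central cells contribute $O(kL^d)+L^d\phi$ outside a set of measure $O(1/\phi)$. This proves (b).
\end{proof}

\begin{proof}[Proof of \eqref{conv} and of Theorem~\ref{second}(b)]
Up to a null set, the manifold is covered by countably many sets $f(B)$ of the kind considered above. Put $\phi_k=\min\{\varphi(k/2),k^2\}$. This sequence is nondecreasing and $\sum1/\phi_k<\infty$, so $k=o(\phi_k)$.

In the setting of Theorem~\ref{main}, fix $0<\e<1$ and apply Proposition~\ref{tail}(b) with $\phi=\e\phi_k$. By the Borel--Cantelli lemma, for almost every $x$,
\[
\Sigma_k(x)\le2C\e\,2^{dk}\phi_k\qquad\text{for all large }k .
\]
In particular no $P_{f(x)}(q)$ vanishes, since otherwise all multiples of $q$ would give zero divisors.

Given a large $N$, let $k$ be the least integer with $N^d<2^{2^k}$. Then $2^k\asymp\log N$ and $k/2\le\log\log N$. Proposition~\ref{upper} gives
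\[
\Delta^*(f(x);N)\ll O_{x,\e}(1)+(\log N)^d+\e(\log N)^d\varphi(\log\log N).
\]
Letting $\e\to0$ along a sequence proves \eqref{conv}. The same argument with Proposition~\ref{tail}(a) has one more factor $k\ll\log\log N$, and proves Theorem~\ref{second}(b).
\end{proof}

\section{Divergent part of the main theorems}\label{sec:div}

Put $r=d-1$ and $Y_k=2^{2^k}$. We need the following supply of small divisors.

\begin{proposition}\label{small}
Let $g:[0,1]\to\R^r$ be Lipschitz. Let $\eta_k\in\{0\}\cup[k^{-2},1]$ satisfy $\sum\eta_k=\infty$. Then, for almost every $z\in[0,1]$,
\[
\min_{q\le Y_k}P_{(z,g(z))}(q)<\eta_k2^{-dk}\qquad\text{for infinitely many }k .
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{second}(a), assuming Proposition~\ref{small}]
After permuting coordinates, $\M$ is locally a $C^1$ graph over its first $\dim\M$ coordinates. By Fubini's theorem and periodicity, it suffices to treat the points $\bma=(z,g(z))$ of a Lipschitz graph.

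Fix $\e>0$. Let $\eta_k=\min\{1,\e/\varphi(k)\}$ if this number is at least $k^{-2}$, and let $\eta_k=0$ otherwise. Then $\sum\eta_k=\infty$. For almost every $z$, Proposition~\ref{small} gives infinitely many $k$ for which $\varphi(k)\le\e k^2$ and some $q\le Y_k$ has $1/P_{\bma}(q)>2^{dk}\varphi(k)/\e$.

For large such $k$, Proposition~\ref{lower} with $X=Y_k^2$ gives $N\le Y_k^2$ with
\[
\Delta(\bma;N)\gg_d\e^{-1}2^{dk}\varphi(k).
\]
These $N$ tend to infinity, since $\Delta(\bma;N)\le N^d$. They satisfy $\log N\ll2^k$ and $\log\log N\le k$. So the upper limit in \eqref{div} is $\gg_d1/\e$. Let $\e\to0$ along a sequence.
\end{proof}

We prove Proposition~\ref{small} by following the continued fraction of $z$ and regarding the other coordinates as a point of a torus. \citet{ChowYang} treat lines in the plane by a related reduction to affine lattices.

\subsection{Renormalization}

From now on $m$ denotes a time, and probabilities refer to Lebesgue measure on $[0,1]$. Let $\G u=\{1/u\}$ be the Gauss map. Let $p_l/q_l$ be the convergents of $u$, and put
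\[
M_l(u)=\begin{pmatrix}p_{l-1}&p_l\\q_{l-1}&q_l\end{pmatrix},\qquad\text{so that}\quad M_{m+l}(u)=M_m(u)M_l(\G^mu).
\]
We use the following standard facts \citep{KhinchinCF}.
\begin{itemize}
\item[(F1)] We have $\det M_l=(-1)^l$ and $q_l\ge2^{(l-1)/2}$. The pair $(p_l,q_l)$ determines the first $l$ digits. The cylinder with these digits has length at most $q_l^{-2}$.
\item[(F2)] Given the first $m$ digits, $t=\G^mu$ has density $(1+y)/(1+yt)^2$, where $y=q_{m-1}/q_m$. This density lies in $[1/2,2]$.
\item[(F3)] There is an absolute constant $C_*$ such that $q_l>2^{C_*l}$ has probability at most $2^{-l}$.
\end{itemize}

For an $r\times2$ matrix $\Xi$ over $\T$ with columns $\xi,\xi'$, define
\[
\mu(u,\Xi;X)=\min_{\substack{0\le a\le b\le X\\b\ge1}}b\,|bu-a|\prod_{j=1}^r\|a\xi_j+b\xi_j'\| ,
\]
where $a,b$ are integers. Thus $\mu(z,(0,\beta);X)=\min_{q\le X}P_{(z,\beta)}(q)$. Clearly
\begin{equation}\label{lip}
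|\mu(u,\Xi;X)-\mu(\tilde u,\tilde\Xi;X)|\ll X^3\big(|u-\tilde u|+\|\Xi-\tilde\Xi\|\big).
\end{equation}

If $0\le a\le b$ and $(a',b')^{\mathsf T}=M_m(u)(a,b)^{\mathsf T}$, then $0\le a'\le b'\le2bq_m$ and
\begin{equation}\label{vec}
b'|b'u-a'|=\frac{b'\,|b\,\G^mu-a|}{q_m+q_{m-1}\G^mu}\le2b\,|b\,\G^mu-a| .
\end{equation}
Consequently
\begin{equation}\label{renorm}
\mu(u,\Xi;2q_mX)\le2\,\mu(\G^mu,\Xi M_m(u);X).
\end{equation}

\subsection{A random point of the torus}

\begin{lemma}\label{model}
Let $l$ be large and $0<\e\le l^{-d}$. For $(u,\Xi)$ uniformly distributed in $[0,1]\times\T^{2r}$, the event $\mu(u,\Xi;2^l)<\e$ has probability $\gg_d\e l^d$.
\end{lemma}

\begin{proof}
Let $i_0=\lfloor l/(2C_*)\rfloor$. By (F3), at least half of all $u$ have $q_{i_0}\le2^{l/2}$. Fix such a $u$.

For each $1\le i\le i_0$, take the coprime pairs $(a,b)$ with $2^{l/8}\le b\le2^{l/4}$ and
\[
a/b\in(1/3,1/2)\ \text{ if the $(i+1)$st digit of $u$ is $1$},\qquad a/b\in(1/2,1)\ \text{ otherwise}.
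\]
Form $(a',b')^{\mathsf T}=M_i(u)(a,b)^{\mathsf T}$. Then $b'\le2^l$, and $b'|b'u-a'|\le2b^2$ by \eqref{vec}. The reduced fraction $a'/b'$ lies in the cylinder of $u$ of rank $i$, but not in that of rank $i+1$. So all the vectors $(a',b')$ are pairwise non-proportional.

It follows that the events
\[
\prod_{j=1}^r\|a'\xi_j+b'\xi_j'\|<\frac\e{2b^2}
\]
are pairwise independent in $\Xi$. Each implies $\mu(u,\Xi;2^l)<\e$. Each has probability $\gg\e b^{-2}l^{r-1}$, since $\{y\in\T^r:\prod\|y_j\|<\tau\}$ has measure $\asymp\tau(\log1/\tau)^{r-1}$ for small $\tau$. The sum $S$ of these probabilities is $\gg\e l^{r+1}=\e l^d$. By Cauchy--Schwarz, the union has probability at least $S/(1+S)$.
\end{proof}

\subsection{An arbitrary point of the torus}

Fix a sufficiently small $\lambda=\lambda(d)>0$. For a large integer $L$, put
\[
l_i=\lfloor\lambda^iL\rfloor,\qquad H_i=2^{l_i},\qquad m_i=l_1+\dots+l_i\qquad(1\le i\le4).
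\]
The next lemma is proved in Appendix~\ref{app:equi}.

\begin{lemma}\label{equi}
Let $L$ be large in terms of $d$. Suppose that $\mu(u_0,\Xi;2^L)\ge L^{-d-1}$ for some $u_0\in[0,1]$. Then the law $\nu$ of $\Xi M_{m_3}(u)$ gives every cube of side $H_4^{-4}$ in $\T^{2r}$ at least half its volume.
\end{lemma}

\begin{lemma}\label{every}
Let $L$ be large in terms of $d$, and let $L^{-d-1}\le\e\le L^{-d}$. Then for every $\Xi$,
\[
|\{u\in[0,1]:\ \mu(u,\Xi;2^L)<\e\}|\gg_d\e L^d .
\]
\end{lemma}

\begin{proof}
If the hypothesis of Lemma~\ref{equi} fails, the set is all of $[0,1]$. So assume that it holds, and partition $\T^{2r}$ into cubes of side $H_4^{-4}$. By \eqref{lip}, if $\mu(t,\cdot\,;H_4)<\e/4$ at one point of a cube, then $\mu(t,\cdot\,;H_4)<\e/2$ on the whole cube. Lemmas~\ref{model} and~\ref{equi} therefore give
\[
(\mathrm{Leb}\times\nu)\{(t,\Xi'):\ \mu(t,\Xi';H_4)<\e/2\}\gg\e L^d .
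\]
By (F2), the event $\mu(\G^{m_3}u,\Xi M_{m_3}(u);H_4)<\e/2$ has probability $\gg\e L^d$ as well. By (F3), we have $2q_{m_3}H_4\le2^L$ outside a set of measure $2^{-m_3}$. Now apply \eqref{renorm}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{small}]
Fix $k_0$ with $2^{k_0}\ge C_*+1$. For large $k$ with $\eta_k\ne0$, put
\[
m=2^{k-k_0},\qquad L=\lfloor m/10\rfloor,\qquad\e=\eta_k2^{-dk}/4 .
\]
Then $L^{-d-1}\le\e\le L^{-d}$. The matrix $\Xi_k(z)=(0,g(p_m/q_m))M_m(z)$ depends only on the first $m$ digits of $z$. Let $E_k$ be the union of the cylinders of rank $2m$ which contain a point $z$ with
\[
\mu(\G^mz,\Xi_k(z);2^L)<\e .
\]
For all other $k$, let $E_k$ be empty.

The event $E_k$ depends on the first $2^{k+1-k_0}$ digits. By (F2) and Lemma~\ref{every}, its conditional probability given the first $2^{k-k_0}$ digits is $\gg\eta_k$ for large $k$. L\'evy's conditional Borel--Cantelli lemma shows that almost every $z$ lies in infinitely many $E_k$.

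Let $z\in E_k$. On a cylinder of rank $2m$, the value of $\G^mz$ varies by $O(2^{-m})$. Since $g$ is Lipschitz,
\[
\|(0,g(z))M_m(z)-\Xi_k(z)\|\ll q_m\cdot q_m^{-2}\ll2^{-m/2}.
\]
By \eqref{lip}, we get $\mu(\G^mz,(0,g(z))M_m(z);2^L)<\e+O(2^{3L-m/2})<2\e$ for large $k$. By \eqref{renorm}, some $q\le2^{L+1}q_m$ has $P_{(z,g(z))}(q)<4\e$. Finally, (F3) shows that for almost every $z$ we have $2^{L+1}q_m\le Y_k$ for all large $k$.
\end{proof}

This completes the proofs of Theorems~\ref{main} and~\ref{second}, apart from the two deferred lemmas.

\appendix

\section{Proof of Lemma~\ref{trans}}\label{app:trans}

Let $e_0,\dots,e_d$ be the standard row vectors, and let $p(x)=(1,f(x))$. Let $g(x)$ be the matrix with rows $Qp(x),e_1/T_1,\dots,e_d/T_d$. Thus $a_b(x)=g(x)b$ and $\det g(x)=1$. Fix $\kappa\in\{1,2\}$ and put $K=\binom n\kappa$. Matrices act on exterior powers in the usual way, and we use the maximum norm in the standard basis.

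The following is a quantitative form of the expansion lemma of \citet{Shah}. Convexity is also central to the approach of \citet{PYang}.

\begin{lemma}\label{expand}
Let $B_0$ be a ball in the domain of $f$, and let $0<r<K$. For every decomposable $\omega\in\bigwedge^r(\bigwedge^\kappa\R^n)$,
\[
\sup_{x\in B_0}|g(x)\omega|\gg T_d^{1/d}|\omega| ,
\]
uniformly in $T_1\ge\dots\ge T_d\ge1$.
\end{lemma}

\begin{proof}
Call $(z_0,\dots,z_d)\in B_0^n$ \emph{admissible} if, for each $1\le l\le n$, any $l$ of the rows $p_i=p(z_i)$ form a basis together with $e_l,\dots,e_d$. By analyticity and linear independence, the admissible tuples form a dense open set. Fix one, let $P$ be the matrix with rows $p_0,\dots,p_d$, and put $\Omega=\max_i|g(z_i)\omega|$.

For $1\le l\le d$ let $Q_l=(T_l\cdots T_d)^{1/l}$. For $I\subset\{0,\dots,d\}$ of size $l$, let $g_I$ have rows $Q_lp_i$ ($i\in I$) followed by $e_l/T_l,\dots,e_d/T_d$. We show by induction on $l$ that $|g_I\omega|\ll\Omega$. For $l=1$ this is the definition of $\Omega$.

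Suppose that it holds for $l$. Let $J$ have size $l+1$, and let $i\in J$. Define $g_{J,i}$ to have one row for each $i'\in J$, equal to $Q_lp_{i'}$ if $i'\ne i$ and to $p_i/T_l$ if $i'=i$, followed by $e_{l+1}/T_{l+1},\dots,e_d/T_d$. Since $T_l\ge\dots\ge T_d$, the row $p_i/T_l$ is a combination of the rows of $g_{J\setminus\{i\}}$ with bounded coefficients. Hence
\begin{equation}\label{gJi}
|g_{J,i}\,\omega|\ll\Omega .
\end{equation}
The matrices $g_{J,i}$, $i\in J$, have the form $D_iP_J$, with one matrix $P_J$ and positive diagonal matrices $D_i$. If $l<d$, the geometric mean $D$ of the $D_i$ satisfies $DP_J=g_J$, because $Q_l^l/T_l=Q_{l+1}^{l+1}$. A diagonal matrix multiplies each coordinate of $P_J\omega$ by a monomial in its entries. So $|g_J\omega|\le\max_i|g_{J,i}\omega|\ll\Omega$, which completes the induction.

Now use \eqref{gJi} with $l=d$. Here $P_J=P$, and $D_i$ has the entry $T_d^{-1}$ in place $i$ and $T_d^{1/d}$ elsewhere. Consider a coordinate whose monomial has exponents $(c_0,\dots,c_d)$, not all equal. Choose $i$ with $c_i$ minimal. Then $D_i$ multiplies this coordinate by at least $T_d^{1/d}$. Let $\Pi$ be the projection onto all such coordinates. We have shown that
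\[
\Omega\gg T_d^{1/d}\,|\Pi P\omega| .
\]

The decomposable unit vectors form a compact set. It therefore suffices to find, for each decomposable $\omega\ne0$, an admissible tuple with $\Pi P\omega\ne0$. Suppose that there is none. Then, for every admissible tuple, the line $\R\omega$ is preserved by $P^{-1}DP$ for all invertible diagonal $D$. So the Lie algebra of its stabilizer contains the rank one matrices $v_ip_i$, where $v_i$ is the $i$th column of $P^{-1}$.

Moving $z_i$ slightly changes $v_i$ only by a scalar, while the resulting rows $p(z_i)$ span all row vectors. Since the $v_i$ form a basis, the Lie algebra contains every matrix. Thus $\omega$ represents a proper nonzero invariant subspace of $\bigwedge^\kappa\R^n$. This contradicts the irreducibility of that representation.
\end{proof}

A function $\psi$ is \emph{$(C,\beta)$-good} on $V$ if, for every ball $B'\subset V$ and every $\e>0$,
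\[
|\{x\in B':|\psi(x)|<\e\sup\nolimits_{B'}|\psi|\}|\le C\e^\beta|B'| .
\]
We use two results of \citet{KM}.
\begin{itemize}
\item By their Lemma 3.1 and Proposition 3.4, a finite-dimensional space of analytic functions admits $C,\beta$ and a neighbourhood of $x_0$ on which every maximum of absolute values of its members is $(C,\beta)$-good.
\item Their Theorem 5.2 concerns a ball $B_0$, a continuous map $\mathsf H:3^KB_0\to\mathrm{GL}_K(\R)$ and a number $0<c_0\le1/K$. Suppose that, for the exterior product $\omega$ of a basis of any nonzero primitive subgroup of $\Z^K$, the function $|\mathsf H(x)\omega|$ is $(C,\beta)$-good on $3^KB_0$ and has supremum at least $c_0$ on $B_0$. Then, for $\e\le c_0$, the set of $x\in B_0$ for which $\mathsf H(x)\Z^K$ has a nonzero vector of norm less than $\e$ has measure $\ll(\e/c_0)^\beta|B_0|$.
\end{itemize}

\begin{proof}[Proof of Lemma~\ref{trans}]
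Define a linear form $\ell_x$ on $\bigwedge^\kappa\R^n$ by
\[
\ell_x(a)=\pi_{x,1}(a)\quad(\kappa=1),\qquad\ell_x(a\wedge\tilde a)=\det(\pi_x(a),\pi_x(\tilde a))\quad(\kappa=2).
\]
Its coefficients are bounded. Because $f_1=x_1$ and $f_j=x_2$, the coefficient of the coordinate with index $1$, respectively $(1,j)$, equals $1$. Let $E(x)$ be the linear map which replaces that coordinate by $\ell_x/\theta$ and keeps the others. Then $E(x)^{-1}$ is bounded and $\det E(x)=1/\theta$. Put
\[
\mathsf H(x)=\theta^{1/K}E(x)\textstyle\bigwedge^\kappa g(x),\qquad\text{so that}\quad\det\mathsf H(x)=1 .
\]

All minors of $\mathsf H$ lie in a fixed finite-dimensional space of analytic functions, namely the polynomials of bounded degree in $f$, $\partial_1f$ and $\partial_2f$. So the goodness hypothesis holds on a small ball $B_0\supset2B$, with $C,\beta$ independent of the parameters. For a subgroup of rank less than $K$, Lemma~\ref{expand} gives
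\[
\sup_{B_0}|\mathsf H\omega|\gg\theta\,T_d^{1/d}\ge1 .
\]
For rank $K$ the value is $1$. Hence the theorem applies with a fixed $c_0$.

If (i) holds and $\kappa=1$, or if (ii) holds and $\kappa=2$, then $\mathsf H(x)\Z^K$ has a nonzero vector of norm at most $2\theta^{1/K}\rho^{10}$. For $C_1$ sufficiently large, this happens on a set of measure $O(1/\rho)$.
\end{proof}

\section{Proof of Lemma~\ref{equi}}\label{app:equi}

The principle that non-concentration improves to equidistribution under a linear action on a torus comes from \citet{BFLM}; see also \citet{Kim}. Our case needs only the following form of the large sieve.

Let $S$ be a trigonometric polynomial on $\T^D$ with frequencies of norm $O(Y)$, where $Y\ge1$. Suppose that a random point $\zeta$ lies in each cube of side $1/Y$ with probability at most $\varpi$. Then
\begin{equation}\label{sieve}
\E|S(\zeta)|^2\ll\varpi\,Y^D\int_{\T^D}|S|^2 .
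\end{equation}
Indeed, $S=S*V$ for a kernel with $|V(\zeta)|\ll Y^D(1+Y\|\zeta\|)^{-D-1}$, and so $|S|^2\ll|S|^2*|V|$.

Let $\cG_X$ be the set of values of $M_l$ with $X\le q_l<2X$. By (F1), $\#\cG_X\ll X^2$. Suppose that $Z$ is a $2\times2$ matrix over $\T$ depending only on the first $m$ digits. Then
\begin{equation}\label{split}
\big|\E\,e\big(\tr(ZM_l(\G^mu))\big)\big|\ll2^{-l}+\sum_X\ \sup_{|c_\gamma|\le X^{-2}}\E\Big|\sum_{\gamma\in\cG_X}c_\gamma\,e(\tr(Z\gamma))\Big| ,
\end{equation}
where $X$ runs over the powers of two in $[2^{l/2}/4,\,2^{C_*l}]$ and the $c_\gamma$ are deterministic. To see this, discard the event in (F3) and condition on the first $m$ digits. By (F2), the conditional probability of $\gamma\in\cG_X$ is a function $c_\gamma(y)$ with $|c_\gamma|+|c_\gamma'|\ll X^{-2}$. Writing $c_\gamma(y)=c_\gamma(0)+\int_0^yc_\gamma'$ removes the dependence on $y$.

Throughout, $\bk$ is a row vector in $\Z^r$. We use that any fixed power of $H_{i+1}$ is smaller than any fixed positive power of $H_i$, once $\lambda$ is small enough.

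\medskip
\emph{Step 1: a Diophantine condition.} Let $H=H_2^2$ and $A_0=d(d+3)$. We claim that
\begin{equation}\label{dioph}
\|\bk\Xi\|\ge H^{-A_0}\qquad(0<|\bk|\le H).
\end{equation}
Suppose that this fails for some $\bk$. Put $\delta=H^{-d-3}$ and $X=\lceil CH\delta^{1-r}\rceil$, where $C=C(d)$ is large. For $0\le b\le X$, the point $y_b=\lfloor bu_0\rfloor\xi+b\xi'$ satisfies $\|\bk\cdot y_b\|\le2XH^{-A_0}\le\delta$.

The grid cubes of side $\delta$ which meet $\{y\in\T^r:\|\bk\cdot y\|\le\delta\}$ lie in a set of measure $O(H\delta)$. So there are $O(H\delta^{1-r})$ of them, and two of the $y_b$ share a cube. Subtracting, we find $0\le a\le b\le X$ with $b\ge1$, $|bu_0-a|\le1$ and $\|a\xi+b\xi'\|\le\delta$. As $X\le2^L$, this gives
\[
\mu(u_0,\Xi;2^L)\le X\delta^r\ll H^{-d-2},
\]
contrary to the hypothesis.

\medskip
\emph{Step 2: non-concentration in one coordinate.} Let $0<|\bk|\le H_2$ and $(\zeta_1,\zeta_2)=\bk\Xi$. The second entry of $\bk\Xi M_{m_1}$ is $p_{m_1}\zeta_1+q_{m_1}\zeta_2$. We claim that it lies in a given arc of length $\sigma\ge1/H_2$ with probability $O(L\sigma)$.

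Majorize the arc by a Fej\'er kernel of degree at most $1/\sigma$ and use \eqref{dioph}. The number of integer pairs $(p,q)\in[0,2X]^2$ with $p\zeta_1+q\zeta_2$ in the arc is
\[
\ll\sigma X^2+XH^{A_0}\ll\sigma X^2\qquad(X\ge H_1^{1/2}/4).
\]
Each pair with $q\ge X$ has probability at most $X^{-2}$. By (F1) and (F3), only $O(L)$ dyadic values of $X$ matter, up to an error $1/H_1$. The claim follows.

\medskip
\emph{Step 3: equidistribution of one row.} Keep $\bk$ as above, and let $v\in\Z^2$ be a column with $0<|v|\le H_2$. Put $\zeta=\bk\Xi M_{m_1}\in\T^2$. Apply \eqref{split} with $m=m_1$, $l=l_2$ and $Z=v\zeta$. The inner sum is $S(\zeta)=\sum_\gamma c_\gamma e(\zeta\gamma v)$, with frequencies of norm $O(X|v|)$.

Let $v_0$ be the primitive vector in the direction of $v$. Complete it to a basis $v_0,v_1$ of $\Z^2$ with $|v_1|\le|v|$. Given $w=\gamma v_0$, the vector $\gamma v_1$ is determined up to multiples of $w$, because $\det\gamma$ is fixed. So at most $O(X|v|/|w|)$ matrices give the same $w$, and
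\[
\int_{\T^2}|S|^2\ll X^{-4}\sum_{0<|w|\ll X|v|}\frac{X^2|v|^2}{|w|^2}\ll LX^{-2}|v|^2 .
\]
By Step 2, we may use \eqref{sieve} with $Y=X|v|$ and $\varpi\ll LH_2^{-1/2}$. This gives $\E|S|\ll L|v|^2H_2^{-1/4}$. Summing over $X$, we get
\[
|\E\,e(\bk\Xi M_{m_2}v)|\ll|v|^2H_2^{-1/5}.
\]
Now majorize a square of side $\sigma\ge H_2^{-1/20}$ by a product of Fej\'er kernels. The probability that $\bk\Xi M_{m_2}$ lies in it is
\begin{equation}\label{row}
\ll\sigma^2+\sigma^{-2}H_2^{-1/5}\ll\sigma^2 .
\end{equation}

\medskip
\emph{Step 4: additive energy.} We claim that $\gamma_1+\gamma_2=\gamma_3+\gamma_4$ has $O(X^{11/2})$ solutions in $\cG_X$, for $l\ge2$. Fix $\gamma_3,\gamma_4$, and write
\[
\gamma_3+\gamma_4=\begin{pmatrix}A&B\\C&D\end{pmatrix},\qquad\gamma_1=\begin{pmatrix}x&y\\z&t\end{pmatrix},\qquad E=AD-BC,\qquad\epsilon=(-1)^l .
\]
All matrix entries are positive and $O(X)$. The conditions $\det\gamma_1=\det\gamma_2=\epsilon$ give $xt-yz=\epsilon$ and $At+Dx-Bz-Cy=E$. Eliminating $t$, we obtain
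\[
(Ay-Bx)(Az-Cx)=Ex(A-x)-\epsilon A^2 .
\]
The right side is a nonzero polynomial in $x$, so it vanishes for at most two values of $x$. Each of these allows $O(X)$ pairs $(y,z)$. Every other $x$ allows $O(X^{1/2})$ pairs, by the divisor bound. So there are $O(X^{3/2})$ choices of $\gamma_1$, and the claim follows.

\medskip
\emph{Step 5: joint equidistribution.} Let $\mathbf K$ be a nonzero integer $2\times r$ matrix with $|\mathbf K|\le H_2$. Apply \eqref{split} with $m=m_2$, $l=l_3$ and $Z=\mathbf K\Xi M_{m_2}\in\T^4$. One row of $\mathbf K$ is nonzero, and $1/X\ge H_2^{-1/20}$. By \eqref{row}, the point $Z$ lies in each cube of side $1/X$ with probability $O(X^{-2})$.

Let $S$ be the inner sum in \eqref{split}. Applying \eqref{sieve} to $S^2$ and using Step 4, we get
\[
\E|S|^4\ll X^{-2}\cdot X^4\cdot X^{-8}X^{11/2}=X^{-1/2}.
\]
Summing $\E|S|\ll X^{-1/8}$ over $X$ shows that every nontrivial Fourier coefficient of $\nu$ with frequency of norm at most $H_2$ is $O(H_3^{-1/16})$.

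By the Erd\H{o}s--Tur\'an--Koksma inequality \citep{DT}, the $\nu$-measure of any box differs from its volume by $O(H_2^{-1}+L^{2r}H_3^{-1/16})$. For small $\lambda$ and large $L$, this is less than $\frac12H_4^{-8r}$. The lemma is proved.\qed

\end{document}
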